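\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Microscopic shocks for non-attractive dynamics]{Microscopic shocks and their fluctuations\\ for degenerate, non-attractive dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that shocks in one-dimensional asymmetric lattice gases are sharp on the lattice scale and have Brownian fluctuations, without assuming attractiveness, integrability or weak asymmetry. The dynamics has finite range and Bernoulli invariant measures, and its rates may vanish. Seen from the shock, the process converges in total variation to a travelling wave, which approaches the two product measures exponentially fast in space. We also identify the limit of the density fluctuation field across the shock. The results cover every entropic shock of a non-degenerate model with strictly concave or convex flux. They also cover the high density shocks of the kinetically constrained porous medium model, whose flux is neither. Couplings are replaced by an entropy inequality in which the conditional entropy of each site is weighted by an exponential of the height function.
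\end{abstract}

\maketitle

\section{Introduction}

The fluctuations of one-dimensional conservative particle systems are now well understood when the asymmetry is weak and the system is close to equilibrium. If the asymmetry is of order $n^{-\gamma}$, where $n$ is the scaling parameter, the density fluctuation field converges to an Ornstein--Uhlenbeck process for $\gamma>\frac12$ and to the stochastic Burgers equation for $\gamma=\frac12$; see \cite{BG,GJ,GJS,GP,Yang}. Blondel, Gon\c calves and Simon \cite{BGS} showed that this remains true for the porous medium model of \cite{GLT}, whose rates vanish on a large set of configurations.

When the asymmetry is fixed ($\gamma=0$) and the system is far from equilibrium, the density is expected to follow an inviscid equation of Burgers type,
\begin{equation}\label{eq:burgers}
\partial_t\rho+\partial_xF(\rho)=0 .
\end{equation}
Its basic solutions are shocks, that is, jumps between two densities $\rho_-$ and $\rho_+$ which travel at the speed $\sigma=(F(\rho_+)-F(\rho_-))/(\rho_+-\rho_-)$. This raises two classical questions \cite{Spohn}. Does the jump stay sharp on the scale of the lattice as time goes to infinity? How do its position and the density around it fluctuate?

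Both questions have been answered for the nearest neighbour asymmetric simple exclusion process. Ferrari, Kipnis and Saada \cite{FKS} constructed a microscopic travelling wave (see also \cite{Fer}), and it was computed in the totally asymmetric case in \cite{DJLS}. Ferrari and Fontes \cite{FF} proved that the shock has Brownian fluctuations, inherited from the initial data. Related results are known for models with a variational representation \cite{Sep} and for models with special product shock measures \cite{BFKR}. For exclusion with longer jumps, Bramson and Mountford \cite{BM} treated the shock between the empty and the full configuration. All these works use monotone couplings or exact formulas.

Much less is known for systems with neither. The derivations of \eqref{eq:burgers} in \cite{Rez,BGRS} require attractiveness, and the relative entropy method \cite{Yau} requires a smooth solution. The compensated compactness method \cite{FT} allows shocks, but the symmetric part of the dynamics has to be accelerated by a factor much larger than $\sqrt n$, which again means $\gamma>\frac12$.

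In this article we answer both questions for a general class of finite range dynamics with Bernoulli invariant measures, at fixed asymmetry. We prove that the process seen from the shock converges in total variation to a travelling wave, and that at distance $\ell$ from the shock this wave differs from the product measures by $O(e^{-c\ell})$. We then prove the Ferrari--Fontes formula for the position of the shock, and we identify the limit of the density fluctuation field. Apart from irreducibility, the only assumption is an explicit condition on the flux (Definition \ref{def:regular}). For non-degenerate rates and strictly concave flux it holds for all $0<\rho_-<\rho_+<1$. For the models of \cite{BGS} with $\gamma=0$ it holds at high density, for instance when $\frac45\le\rho_-<\rho_+<1$ and $m=2$. We make no claim about these models at lower densities. As far as we know, the sharpness of the shock is new even for exclusion processes with non-nearest neighbour jumps.

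We now comment on the method. We reveal the configuration from left to right and attach to each site its conditional relative entropy. This entropy can be multiplied by any positive weight which depends on the sites already revealed, and the dissipation keeps its sign. We choose an exponential of the height function. The resulting inequality shows that information cannot travel from the shock against the characteristics. It follows that an arbitrary perturbation of the shock of width $L$ is squeezed to width $L/2$ in a time of order $L$, and this step can be iterated.

Several ideas are borrowed. Entropy balances with boundary fluxes go back to Holley \cite{Hol}. Testing a single entropy inequality against a function of the primitive of the solution is the device used by De Lellis, Otto and Westdickenberg \cite{DOW} for the Burgers equation. Exponential weights are classical in the stability theory of viscous shocks \cite{Sat}. The use of mobile clusters comes from \cite{GLT,BGS}.

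The paper is organized as follows. Section \ref{sec:model} introduces the models and Section \ref{sec:results} states the results. In Section \ref{sec:strategy} we deduce them from the squeezing property. Section \ref{sec:entropy} proves the weighted entropy inequality, and Section \ref{sec:cor} derives the squeezing property from it.

\section{The microscopic dynamics}\label{sec:model}

\subsection{Description of the model}
A \emph{word} is a finite string of zeros and ones. Two words are \emph{equivalent} if they have the same length and the same number of ones. Fix $r\ge2$ and rates $c(\xi,\xi')\ge0$, indexed by the pairs of distinct equivalent words of length $r$. Let $W_x=\{x,\dots,x+r-1\}$, and let $\eta^{x,\xi'}$ be obtained from $\eta\in\{0,1\}^\Z$ by writing $\xi'$ in the window $W_x$. We study the Markov process $(\eta_t)$ with generator
\[
\mc L=\sum_{x\in\Z}\mc L_x,\qquad \mc L_xf(\eta)=\sum_{\xi'}c(\eta|_{W_x},\xi')\big(f(\eta^{x,\xi'})-f(\eta)\big),
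\]
and we write $\mu P_t$ for its law at time $t$ when $\eta_0\sim\mu$. A \emph{move} is a transition with positive rate. The process is constructed from independent Poisson clocks, one for each triple $(x,\xi,\xi')$. The letters $c$ and $C$ also denote positive constants which may change from line to line.

Our main example is the \emph{porous medium model} with parameters $m\ge2$ and $0<b\le1$. Let $c^m_{x,x+1}(\eta)$ be the number of intervals of $m+1$ sites which contain $x$ and $x+1$ and whose other sites are all occupied. A particle jumps across the bond $\{x,x+1\}$ to an empty site at rate $\frac{1+b}2c^m_{x,x+1}$ to the right and $\frac{1-b}2c^m_{x,x+1}$ to the left. This is the model of \cite{BGS} with $\gamma=0$, and $r=2m$. It is not attractive, since an isolated particle never leaves its site, whereas it does so when other particles are added.

\subsection{Invariant measures}
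Let $\nu_\rho$ be the Bernoulli product measure of density $\rho$, and let $\chi(\rho)=\rho(1-\rho)$. We assume the following.
\begin{itemize}
\item[(H1)] There is a function $g$ on words of length $r-1$ such that
\[
\sum_{\xi'}\big(c(\xi',\xi)-c(\xi,\xi')\big)=g(\xi_2\cdots\xi_r)-g(\xi_1\cdots\xi_{r-1}).
\]
\end{itemize}
This is a restatement of the invariance of the measures $\nu_\rho$. Indeed, expand the left-hand side in products of centered occupation variables. Invariance means that the coefficients of the translates of each product add up to zero, that is, that the function is a gradient. For the porous medium model, (H1) is the gradient condition of \cite{BGS}.

\subsection{Blocked configurations}
Fix an integer $m\ge1$. A word is \emph{active} if it contains $m$ ones within at most $m+1$ consecutive letters (a \emph{mobile cluster}), and \emph{blocked} otherwise. In a blocked word, any $m+1$ consecutive letters have density at most
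\[
u_m=\frac{m-1}{m+1}.
\]
We write $1^m$ for the word made of $m$ ones, and we make two irreducibility assumptions.
\begin{itemize}
\item[(H2)] If $c(\xi,\xi')>0$, then $\xi$ and $\xi'$ are active. Moreover there is $r_0$ such that, for all equivalent active words $\alpha,\alpha'$ and all words $\lambda,\lambda'$ of length $r_0$, one can pass from $\lambda\alpha\lambda'$ to $\lambda\alpha'\lambda'$ by moves and reversed moves whose windows lie inside the word.
\item[(H3)] If two configurations differ by a permutation of finitely many sites, and contain infinitely many copies of $1^m$ on both sides of the origin, then finitely many moves lead them to a common configuration.
\end{itemize}
Assumption (H3) is used only for the uniqueness of the travelling wave and the convergence to it. It follows from (H2) when the reverse of each move is a move.

We call the model \emph{non-degenerate} when $m=1$. This includes all models satisfying (H1) in which the exchange $10\to01$ always has positive rate, such as finite range exclusion processes with $p(1)>0$.

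The porous medium model satisfies both assumptions. Its moves displace the hole in a group of $m+1$ sites carrying $m$ particles. Hence, using also reversed moves, a mobile cluster can be turned into the block $1^m$. Jumps to the right realize $1^m0\to01^m$ and $1^m10\to1^m01$. So the block can travel through a word and transpose any two adjacent letters, which gives (H2). For (H3), send blocks from the left, one after the other, through the interval where the two configurations differ. Each block can perform a transposition $10\to01$, and after finitely many passages both words are sorted.

\subsection{Density current}
The \emph{height function} $h_t$ satisfies $h_t(x)-h_t(x-1)=\eta_t(x)$, and $h_0(x)-h_t(x)$ is the net number of particles which have crossed the bond $\{x,x+1\}$ to the right. The instantaneous current $j_x=-\mc Lh(x)$ depends only on the sites $x-r+2,\dots,x+r-1$. The \emph{flux} is the polynomial $F(\rho)=\nu_\rho(j_0)$. For the porous medium model $F(\rho)=bm\rho^m(1-\rho)$, which is convex on $[0,u_m]$ and strictly concave on $[u_m,1]$.

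The \emph{process in a box} is obtained by suppressing the moves whose windows are not inside the box. We use three standard facts.
\begin{itemize}
\item[(F1)] $|h_t(x)-h_0(x)|$ is at most $r$ times a Poisson variable of mean $Ct$.
\item[(F2)] There is $v<\infty$ with the following property. If two configurations agree within distance $vt$ of $x$, then with probability at least $1-Ce^{-ct}$ the processes built from the same clocks agree within distance $r$ of $x$ up to time $t$. One of them may be the process in a box which contains $[x-vt,x+vt]$.
\item[(F3)] Under $\nu_\rho$, for each $\delta>0$, $\P(|h_t(0)-h_0(0)+F(\rho)t|>\delta t)\le Ce^{-ct}$.
\end{itemize}
The first two come from the graphical construction. For (F3), average the height over $\delta t/4$ consecutive sites. The Dynkin martingales have bounded jumps and rates, hence exponential tails. The averaged current has exponential tails at each fixed time by Hoeffding's inequality, and so does its time average by Jensen's inequality.

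\section{Main results}\label{sec:results}

\subsection{Definitions}
For $k\in(0,1)$ and $u\in[0,1]$, let
\begin{gather*}
S_k(u)=u\log\frac uk+(1-u)\log\frac{1-u}{1-k},\qquad Q_k(u)=\int_k^uS_k'(a)F'(a)\,da,\\
\widehat S_k(u)=-u\log k-(1-u)\log(1-k)\ \ge\ S_k(u).
\end{gather*}
Thus $S_k$ is the entropy relative to $\nu_k$ and $Q_k$ is its flux. Note that $Q_k(0)=\int_0^kF/\chi$. A \emph{local state} is a vector $(u,\mathsf f,\mathsf s,\mathsf q)$ which lists a density, a current, an entropy and an entropy current. The compact set $\Sigma_k$ of local states consists of
\begin{itemize}
\item the equilibrium states $(u,F(u),S_k(u),Q_k(u))$, with $0\le u\le1$;
\item the blocked states $(u,0,\mathsf s,Q_k(0))$, with $0\le u\le u_m$ and $S_k(u)\le\mathsf s\le\widehat S_k(u)$.
\end{itemize}
For $m=1$ the only blocked state is the equilibrium state with $u=0$.

\begin{definition}\label{def:regular}
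A density $k\in(u_m,1)$ is \emph{regular} if
\[
G_k:=(u-k)\mathsf q-(\mathsf f-F(k))\mathsf s<0
\]
for all states of $\Sigma_k$ with $u\ne k$.
\end{definition}

Let $F_{u,k}$ be the affine function which agrees with $F$ at $u$ and $k$. On equilibrium states, an integration by parts gives
\begin{equation}\label{eq:G}
G_k=-(u-k)\int_k^u\frac{F(a)-F_{u,k}(a)}{\chi(a)}\,da .
\end{equation}
So on these states regularity says that an upward jump between the densities $u$ and $k$ dissipates the physical entropy.

\begin{proposition}\label{prop:examples}
If $m=1$ and $F$ is strictly concave, every $k\in(0,1)$ is regular. For the porous medium model there is $\rho_m<1$, independent of $b$, such that every $k\in[\rho_m,1)$ is regular. One can take $\rho_2=\frac45$.
\end{proposition}

\begin{proof}
The first claim follows from \eqref{eq:G}. For the porous medium model $G_k$ is proportional to $b$, so let $b=1$. By \eqref{eq:G} and concavity, only the states with $u\le u_m$ have to be checked. On equilibrium states,
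\[
G_k=F(u)S_u(k)+F(k)S_k(u)-(k-u)(k^m-u^m).
\]
As $k\to1$ this converges, uniformly on $[0,u_m]$, to $(1-u)(u^m\log u^{-m}-1+u^m)<0$. On blocked states $G_k\le k^m\big(m(1-k)\widehat S_k(u)-(k-u)\big)$, which converges uniformly to $u-1<0$.

Now let $m=2$ and $k\ge\frac45$. The last bound is affine in $u$. It is negative because $2(1-k)\widehat S_k(0)<0.65$ and $2(1-k)\widehat S_k(\frac13)<0.46<\frac7{15}$. For equilibrium states with $u<k$ we need
\[
\int_u^k\frac{a-u}a\,\frac{k-a}{1-a}\,(a+u+k-1)\,da>0 .
\]
The last factor is at least $a-\frac15$, so this is clear if $u\ge\frac15$. Otherwise, since $(a-u)/a$ is nondecreasing, the integral is at least $1-5u$ times
\[
-\int_0^{1/5}\big(\tfrac15-a\big)\,da+\int_{1/5}^{4/5}\big(\tfrac45-a\big)\big(a-\tfrac15\big)\,da=-0.02+0.036>0.\qedhere
\]
\end{proof}

\subsection{The process seen from the shock}
From now on we assume (H1)--(H3), and we fix $\rho_-<\rho_+$ such that \emph{every $k\in[\rho_-,\rho_+]$ is regular}. Convex fluxes are covered by reflecting space. By \eqref{eq:G}, the polynomial $F$ is concave and not affine on $[\rho_-,\rho_+]$. It is therefore strictly concave there, and
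\[
v_+:=F'(\rho_+)<\sigma<F'(\rho_-)=:v_- .
\]
Let $\rho^*(x)=\rho_-$ for $x\le0$ and $\rho^*(x)=\rho_+$ for $x>0$. Let $\nu^*$ be the product measure with these densities.

If $\eta$ has asymptotic densities $\rho_\pm$ at $\pm\infty$, we define the \emph{position of the shock} $X(\eta)$ as the leftmost minimizer of $h(x)-\bar\rho x$, where $\bar\rho=\frac12(\rho_-+\rho_+)$. By (F1) the asymptotic densities are preserved by the dynamics. Let $\Theta\eta=\eta(X(\eta)+\cdot)$ and $X_t=X(\eta_t)$. By translation invariance, $\Theta\eta_t$ is a Markov process. We denote its law by $\widehat\mu_t=\Theta(\mu P_t)$.

For a bounded interval $I$, let $\Pi_I\mu$ be the law obtained from $\mu$ by keeping the sites of $I$ and resampling the others independently, with density $\rho_-$ on the left of $I$ and $\rho_+$ on its right. We write $\Pi_\ell=\Pi_{[-\ell,\ell]}$, and $\|\cdot\|$ is the total variation distance.

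\subsection{Statement of the convergence results}

\begin{theorem}[Travelling wave]\label{thm:wave}
There is a probability measure $\mu^*\ll\nu^*$ such that, for every initial law $\mu\ll\nu^*$,
\[
\lim_{t\to\infty}\|\widehat\mu_t-\mu^*\|=0 .
\]
It is the only stationary law of the process seen from the shock which is absolutely continuous with respect to $\nu^*$. Moreover there are $c,C>0$ such that
\begin{equation}\label{eq:tails}
\|\mu^*-\Pi_\ell\mu^*\|\le Ce^{-c\ell}\qquad\text{for all }\ell\ge1 .
\end{equation}
\end{theorem}

The \emph{density fluctuation field} in the Euler time scale is
\[
\mc Y^n_t(H)=\frac1{\sqrt n}\sum_{x\in\Z}H\Big(\frac xn\Big)\big(\eta_{nt}(x)-\rho^*(x-\sigma nt)\big).
\]
Let $\Gamma_t(x)=\min(x+v_-t,\sigma t)$ for $x\le0$ and $\Gamma_t(x)=\max(x+v_+t,\sigma t)$ for $x>0$. This is the flow of the characteristics, which stick to the shock when they meet it. It collapses the interval $I_t=[(\sigma-v_-)t,(\sigma-v_+)t]$ to the point $\sigma t$.

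\begin{theorem}[Fluctuations]\label{thm:clt}
Let $\eta_0\sim\mu\ll\nu^*$, $t>0$ and $H\in C_c^\infty(\R)$. As $n\to\infty$, in probability,
\begin{gather}
\mc Y_t^n(H)-\mc Y^n_0(H\circ\Gamma_t)\longrightarrow0,\label{eq:field}\\
(\rho_+-\rho_-)\frac{X_{nt}-\sigma nt}{\sqrt n}+\mc Y_0^n(\one_{I_t})\longrightarrow0.\label{eq:shock}
\end{gather}
Consequently, in the sense of joint finite-dimensional distributions, $\mc Y^n_t(H)$ converges to $\mc Y_0(H\circ\Gamma_t)$, where $\mc Y_0$ is a white noise of intensity $\chi(\rho^*(x))\,dx$, and $(X_{nt}-\sigma nt)/\sqrt n$ converges to a Brownian motion with variance per unit time
\[
\frac{\chi(\rho_-)(v_--\sigma)+\chi(\rho_+)(\sigma-v_+)}{(\rho_+-\rho_-)^2}.
\]
\end{theorem}

\section{Strategy of the proof}\label{sec:strategy}

For a real $L\ge1$ and a word $\omega$ indexed by $[-L,L]\cap\Z$, let $\nu_\omega$ be $\nu^*$ conditioned to agree with $\omega$. Conservation of mass predicts that $\omega$ displaces the shock by
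\[
x_\omega=-\frac1{\rho_+-\rho_-}\sum_{|x|\le L}\big(\omega(x)-\rho^*(x)\big).
\]
Both theorems follow from the next statement, which is proved in Section \ref{sec:cor}.

\begin{proposition}[Squeezing]\label{prop:squeeze}
There is $C_0\ge2$ such that, for each $\delta\in(0,1)$, there is $c>0$ with the following property. For all large $L$ and all $\omega$, if $t=C_0L$ and $I$ is the interval of radius $\delta L$ centered at $x_\omega+\sigma t$, then
\[
\|\nu_\omega P_t-\Pi_I(\nu_\omega P_t)\|\le e^{-cL}.
\]
\end{proposition}

We first draw three consequences. We shall use that $\|\mu-\Pi_I\mu\|\le2\|\mu-\mu'\|$ whenever $\Pi_I\mu'=\mu'$. Averaging over $\omega\sim\nu^*$ and bounding $x_\omega$ by Hoeffding's inequality, we get, for each $\delta>0$,
\begin{equation}\label{eq:macro}
\|\nu^*P_t-\Pi_{[(\sigma-\delta)t,(\sigma+\delta)t]}(\nu^*P_t)\|\le Ce^{-ct}.
\end{equation}

Next we iterate. Let $\mc M_L$ be the set of mixtures of translates of the measures $\nu_\omega$, with $\omega$ indexed by $[-L,L]\cap\Z$. These sets increase with $L$. Proposition \ref{prop:squeeze} with $\delta=\frac14$ shows that $P_{C_0L}$ maps $\mc M_L$ to within distance $Ce^{-cL}$ of $\mc M_{L/2}$. Given $\ell\ge3$ and $t\ge2C_0\ell$, we can write $t=C_0\ell'(2+4+\dots+2^J)$ with $J\ge1$ and $\ell'\in[\ell/3,\ell]$. Apply the previous remark with $L=2^J\ell',\dots,2\ell'$ in turn. Since $P_t$ contracts the total variation distance,
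\[
\operatorname{dist}(\mu P_t,\mc M_\ell)\le\|\mu-\Pi_{2^J\ell'}\mu\|+Ce^{-c\ell}.
\]
If $\mu\ll\nu^*$, the first term vanishes as $t\to\infty$, by martingale convergence. Therefore
\begin{equation}\label{eq:micro}
\limsup_{t\to\infty}\operatorname{dist}(\mu P_t,\mc M_\ell)\le Ce^{-c\ell}.
\end{equation}

Finally, let $\omega$ be indexed by $[-\ell,\ell]\cap\Z$. Under $\nu_\omega$, outside this interval, $h(x)-\bar\rho x$ is a random walk which drifts upwards in both directions. So, with probability at least $1-Ce^{-c\ell}$, $X$ is the leftmost minimizer over $[-2\ell,2\ell]$. This minimizer depends only on the sites of $[-2\ell,2\ell]$. Hence $\Theta\nu_\omega$ is within $Ce^{-c\ell}$ of a measure fixed by $\Pi_{4\ell}$, and \eqref{eq:micro} gives
\begin{equation}\label{eq:tight}
\limsup_{t\to\infty}\|\widehat\mu_t-\Pi_\ell\widehat\mu_t\|\le Ce^{-c\ell}\qquad\text{for all }\mu\ll\nu^*\text{ and }\ell\ge1 .
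\end{equation}

\subsection{Proof of Theorem \ref{thm:wave}}
The range of $\Pi_\ell$ is finite-dimensional. By \eqref{eq:tight}, every sequence $\widehat\mu_{t_j}$ with $t_j\to\infty$ has a subsequence which converges in total variation. The limits satisfy \eqref{eq:tails}, so they are absolutely continuous with respect to $\nu^*$.

\medskip\noindent\textbf{a) Overlap.} We claim that $\|\mu P_1-\mu'P_1\|<1$ for all $\mu,\mu'\ll\nu^*$. Let $A,A'$ be sets of positive $\nu^*$-measure on which the respective densities are bounded away from zero. Finite permutations of the sites preserve the null sets of $\nu^*$. They act ergodically, by the Hewitt--Savage law applied to the pairs $(\eta(1-i),\eta(i))_{i\ge1}$. So some finite permutation maps a part of $A$ of positive measure into $A'$.

By (H3) and countability, we find an interval $I$, words $\omega,\omega'$ on $I$, and a set $B$ of configurations outside $I$, of positive measure, with two properties. First, $\{\omega\}\times B\subset A$ and $\{\omega'\}\times B\subset A'$. Second, moves inside $I$ lead $\omega$ and $\omega'$ to a common word. With positive probability, no clock whose window meets both $I$ and its complement rings before time $1$. On this event the inside and the outside evolve independently, and the inside is in the common word at time $1$ with positive probability. So $\mu P_1$ and $\mu'P_1$ dominate a common nonzero measure.

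\medskip\noindent\textbf{b) Loss of memory.} For $\mu,\mu'\ll\nu^*$, the distance $\|\widehat\mu_t-\widehat\mu_t'\|$ decreases to a limit $d$. Let $(\lambda,\lambda')$ be a limit point of $(\widehat\mu_t,\widehat\mu'_t)$. Then $\|\lambda-\lambda'\|=\|\widehat\lambda_1-\widehat\lambda_1'\|=d$. If $d>0$, this contradicts a) applied to the normalized positive and negative parts of $\lambda-\lambda'$. Hence $d=0$.

\medskip\noindent\textbf{c) Conclusion.} Let $\lambda$ be a limit point of $\widehat\mu_t$ and let $s>0$. Then $\widehat\lambda_s$ is also a limit point, so both measures are absolutely continuous. Applying b) to the pairs $(\mu,\lambda)$ and $(\lambda,\widehat\lambda_s)$ gives $\|\widehat\mu_t-\widehat\mu_{t+s}\|\to0$. Thus $\mu^*:=\lambda$ is stationary. Convergence and uniqueness follow from b). \qed

\subsection{Proof of Theorem \ref{thm:clt}}
Convergence in probability is inherited by absolutely continuous laws. Also, $\mc Y_0^n$ converges to $\mc Y_0$ under any $\mu\ll\nu^*$, since $d\mu/d\nu^*$ can be approximated by local functions. It is therefore enough to prove \eqref{eq:field} and \eqref{eq:shock} for $\mu=\nu^*$.

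\medskip\noindent\textbf{a) Test functions which are constant near the shock.} Suppose that $H$ is constant on $[\sigma t-\delta,\sigma t+\delta]$, and let $H_s(x)=H(\sigma s+\Gamma_{t-s}(x-\sigma s))$ for $s\le t$. This function is smooth, is constant for $|x-\sigma s|\le\delta$, and solves $\partial_sH_s+v_\pm\partial_xH_s=0$ for $\pm(x-\sigma s)>0$. Let $\psi^\pm_s$ be the restriction of $\partial_xH_s$ to this half-line, and let
\[
w^\pm_x=j_x-F(\rho_\pm)-v_\pm(\eta(x)-\rho_\pm).
\]
In Dynkin's formula for $\mc Y^n_s(H_s)$ the martingale has variance $O(1/n)$. The deterministic terms of order $\sqrt n$ add up to $\sqrt n\,tH(\sigma t)\,[F(\rho_-)-F(\rho_+)-\sigma(\rho_--\rho_+)]=0$. Hence, up to an error which vanishes in $L^1$,
\begin{equation}\label{eq:dynkin}
\mc Y_t^n(H)-\mc Y_0^n(H\circ\Gamma_t)=\sum_\pm\int_0^t\frac1{\sqrt n}\sum_x\psi_s^\pm\Big(\frac xn\Big)w_x^\pm(\eta_{ns})\,ds .
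\end{equation}
Cut $[0,nt]$ into intervals of common length $K\in[n^{1/4},2n^{1/4}]$. Discarding the first interval, and freezing $\psi^\pm_s$ on each of the others, costs $O(n^{-1/4})$. By \eqref{eq:macro}, (F2) and the Markov property, the expected absolute value of each remaining contribution differs by at most $Ce^{-cK}$ from its value for the process started from $\nu_{\rho_\pm}$. The Boltzmann--Gibbs principle, Lemma \ref{lem:BG} below, then shows that \eqref{eq:dynkin} vanishes in $L^1$.

\medskip\noindent\textbf{b) Position of the shock.} Define $\widetilde{\mc Y}^n(H)$ like $\mc Y^n_t(H)$, with $\sigma nt$ replaced by $X_{nt}$. Under a component of a measure in $\mc M_\ell$, with probability at least $1-Ce^{-c\ell}$, it is a sum of independent centered variables plus $O(\ell/\sqrt n)$. So \eqref{eq:micro} gives
\begin{equation}\label{eq:static}
\limsup_{n\to\infty}\P\big(|\widetilde{\mc Y}^n(H)|>\eps\big)\le C\eps^{-2}\|H\|_{L^2}^2 .
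\end{equation}
Moreover,
\begin{equation}\label{eq:recenter}
\mc Y^n_t(H)=\widetilde{\mc Y}^n(H)-(\rho_+-\rho_-)\sqrt n\int_{\sigma t}^{X_{nt}/n}H(x)\,dx+O(n^{-1/2}),
\end{equation}
and $X_{nt}/n\to\sigma t$ in probability by \eqref{eq:macro}. Take $0\le H\le1$, equal to $1$ within distance $\delta$ of $\sigma t$ and to $0$ beyond distance $2\delta$. Both $H$ and $H\circ\Gamma_t-\one_{I_t}$ have $L^2$ norm $O(\sqrt\delta)$. Combining a), \eqref{eq:static} and \eqref{eq:recenter}, and letting $\delta\to0$, we obtain \eqref{eq:shock}.

\medskip\noindent\textbf{c) General test functions.} Any $H$ is the sum of a function which is constant near $\sigma t$ and of a function $H_1$ with $H_1(\sigma t)=0$ and arbitrarily small $L^2$ norm. By \eqref{eq:shock}, the integral term in \eqref{eq:recenter} vanishes in probability for $H_1$. Since $\|H_1\circ\Gamma_t\|_{L^2}=\|H_1\|_{L^2}$, \eqref{eq:field} follows from a) and \eqref{eq:static}. \qed

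\section{Weighted entropy inequality}\label{sec:entropy}

Fix $k\in(u_m,1)$. In this section we consider the process in the box $[-N,N]$. The height $h(x)$ is a given constant for $x<-N$, so that $h(y)$ is measurable with respect to $\mc F_y=\sigma(\eta(z):z\le y)$. Expectations are taken with respect to the law at time $t$, and we set
\[
p_y=\P(\eta(y)=1\,|\,\mc F_{y-1}),\qquad e_y=S_k(p_y).
\]
An affine function $\Phi(t,y,h)=a_0t+a_1y+a_2h+a_3$ is called \emph{damping} if there is $c_*>0$ such that
\begin{equation}\label{eq:damping}
(a_0-a_2\mathsf f)\mathsf s+(a_1+a_2u)\mathsf q\le-c_*\mathsf s\qquad\text{on }\Sigma_k .
\end{equation}
Given finitely many affine functions $\Phi_i$ and $\beta>0$, define
\[
\varphi_y=\Big(\sum_ie^{-\beta\Phi_i(t,y,h(y))}\Big)^{-1},\qquad\vartheta_{i,y}=\varphi_y\,e^{-\beta\Phi_i(t,y,h(y))}.
\]
Thus $\varphi_y$ is comparable to $\exp(\beta\min_i\Phi_i)$, and $\sum_i\vartheta_{i,y}=1$.

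\begin{theorem}[Weighted entropy inequality]\label{thm:entropy}
There are $c,C,\beta_0>0$, depending only on the model, on $k$ and on the gradients of the $\Phi_i$, such that for all $\beta\le\beta_0$, all $N$ and all initial laws, the quantities
\[
\mc E(t)=\sum_{|y|\le N}\E[\varphi_ye_y],\qquad
\mc R(t)=\E\Big[\varphi_{-N}+\varphi_N+\sum_{|y|\le N}\ \sum_{i\text{ not damping}}\varphi_y\vartheta_{i,y}\Big]
\]
satisfy
\[
\mc E(t)\le Ce^{-c\beta t}\mc E(0)+C\int_0^te^{-c\beta(t-s)}\mc R(s)\,ds .
\]
The same holds if the sites are revealed from right to left and the height is fixed at the right end.
\end{theorem}

The last assertion follows from the first by reflection. Indeed, reflection changes the signs of $\mathsf f,\mathsf q,a_1,a_2$ and leaves \eqref{eq:damping} unchanged.

We make two reductions. By continuity we may assume that the initial law charges every configuration; then so does the law at any time. We also replace $h(y)$ by $h(y-r)$ in the definitions of $\varphi_y$ and $\vartheta_{i,y}$. This changes them by bounded factors and makes them $\mc F_{y-r}$-measurable. For these weights we prove
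\begin{equation}\label{eq:goal}
\mc E'(t)\le-c\beta\mc E(t)+C\mc R(t).
\end{equation}
We often use that the weights change by a factor $1+O(\beta)$ under a move, or when $y$ changes by a bounded amount.

\subsection{Computing the entropy production}
Let
\[
\iota_y=\eta(y)\log\frac{p_y}k+(1-\eta(y))\log\frac{1-p_y}{1-k},
\]
so that $\E[\iota_y|\mc F_{y-1}]=e_y$ and $\E[\partial_t\iota_y|\mc F_{y-1}]=0$. Let $\bar g(u)=\nu_u(g)$ and $g_x=g(\eta(x)\cdots\eta(x+r-2))-\bar g(k)$. The microscopic \emph{entropy current} is
\[
J_y=-g_y+\sum_{x=y-r+1}^{y-1}\mc L_x(\iota_y+\dots+\iota_{x+r-1}).
\]
Near the ends of the box, the terms which do not fit in the box are omitted.

For a move $\eta\to\eta'=\eta^{x,\xi'}$ with rate $c_{x,\xi'}=c(\eta|_{W_x},\xi')$, let $R_{x,\xi'}$ be the ratio of the conditional probabilities of $\xi'$ and of $\eta|_{W_x}$ given $\mc F_{x-1}$. For $y\ge x+r$, let $K_{x,\xi',y}=S_{p_y(\eta')}(p_y(\eta))\ge0$. With $\Psi(R)=R-1-\log R\ge0$, the \emph{weighted dissipation} is
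\[
\mathfrak D=\sum_{x,\xi'}\E\Big[c_{x,\xi'}\Big(\varphi_x\Psi(R_{x,\xi'})+\sum_{y\ge x+r}\varphi_y(\eta')K_{x,\xi',y}\Big)\Big].
\]

\begin{lemma}\label{lem:production}
We have
\[
\mc E'=\sum_y\E\big[(\partial_t\varphi_y+\mc L\varphi_y)e_y+(\varphi_y-\varphi_{y-1})J_y\big]-\mathfrak D+O(\mc R).
\]
\end{lemma}

\begin{proof}
Since $\varphi_y$ is $\mc F_{y-1}$-measurable, $\E[\varphi_ye_y]=\E[\varphi_y\iota_y]$. Its derivative is
\[
\E[e_y\partial_t\varphi_y]+\sum_x\E[\mc L_x(\varphi_y\iota_y)].
\]
The windows with $x>y$ do not contribute. If $x+r\le y$, the rate is $\mc F_{y-1}$-measurable and $\E[\iota_y(\eta')|\mc F_{y-1}]=e_y-K_{x,\xi',y}$. These are the only moves which can change $\varphi_y$. They produce $\E[e_y\mc L\varphi_y]$ and the second part of $-\mathfrak D$.

It remains to treat the pairs with $y\in W_x$. For fixed $x$ their contribution is
\begin{equation}\label{eq:near}
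\E\Big[\varphi_x\,\mc L_x\sum_{y\in W_x}\iota_y\Big]+\sum_{y\in W_x}\E\big[(\varphi_y-\varphi_x)\mc L_x\iota_y\big].
\end{equation}
Moves conserve the number of particles, so they change $\sum_{y\in W_x}\iota_y$ by $\log R=R-1-\Psi(R)$, where $R=R_{x,\xi'}$. By (H1),
\[
\E\Big[\sum_{\xi'}c_{x,\xi'}(R_{x,\xi'}-1)\,\Big|\,\mc F_{x-1}\Big]=\E[g_{x+1}-g_x\,|\,\mc F_{x-1}].
\]
After a summation by parts, the first term of \eqref{eq:near} therefore gives the term $-g_y$ of $J_y$, the first part of $-\mathfrak D$, and boundary terms $O(\mc R)$. Writing $\varphi_y-\varphi_x$ as a sum of increments, the second term gives the rest of $J_y$.
\end{proof}

\subsection{The entropy current}
Let $\pi$ be a positive probability measure on the words of a fixed length, with letters indexed from $0$. We define $p_y,e_y,\iota_y,J_y$ for $\pi$ as above. Let $\mc H(\pi)=\sum_y\E_\pi[e_y]$ be its entropy relative to $\nu_k$, and let
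\[
\mc D(\pi)=\sum_{\omega\to\omega'}\pi(\omega)\,c(\omega\to\omega')\,\Psi\Big(\frac{\pi(\omega')}{\pi(\omega)}\Big).
\]
The sum is over the moves inside the word, and $c(\omega\to\omega')$ is the rate of the move. The conditional probability which appears in $\iota_y(\omega)$ lies between $\pi(\omega)$ and $1$, and $|\log R|\le C(1+\Psi(R))$. Hence, for each move,
\begin{equation}\label{eq:log}
\pi(\omega)\,|\iota_y(\omega')-\iota_y(\omega)|\le C\big(\sqrt{\pi(\omega)}+\mc D(\pi)\big).
\end{equation}

\begin{lemma}\label{lem:current}
For words of length at least $2r-2$, let $\mc J(\pi)=\E_\pi[J_{r-1}]$. Then $\mc J$ and its differential vanish at $\nu_k$, and $|\mc J|\le C(\mc H+\mc D)$. Moreover $\mc J(\nu_u)=Q_k(u)$ for $0<u<1$. Finally, $-g_y=Q_k(0)$ on blocked words and $-g_y=Q_k(1)$ on words without holes.
\end{lemma}

\begin{proof}
Write $\nu=\nu_k$, $\pi=(1+\psi)\nu$ and $\psi_z=\nu(\psi|\mc F_z)$. Then $\iota_z=\psi_z-\psi_{z-1}+O(\|\psi\|_\infty^2)$. By (H1), $\nu(\mc L_xf)=\nu(f(g_{x+1}-g_x))$ for every $f$. With $y=r-1$, the expansion of $\mc J$ up to first order is thus
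\begin{multline*}
-\nu(\psi g_y)+\sum_{x=0}^{y-1}\nu\big((\psi_{x+r-1}-\psi_{y-1})(g_{x+1}-g_x)\big)\\
=-\nu(\psi g_y)+\nu\big((\psi-\psi_{y-1})(g_y-g_0)\big).
\end{multline*}
This vanishes, because $g_0$ is $\mc F_{y-1}$-measurable while $g_y$ is centered and independent of $\mc F_{y-1}$. The bound on $|\mc J|$ follows from Pinsker's inequality near $\nu_k$ and from \eqref{eq:log} elsewhere.

For $\pi=\nu_u$ we have $\iota_z=S_k'(u)\eta(z)+\text{const}$, so $\mc J(\nu_u)=S_k'(u)F(u)-\bar g(u)+\bar g(k)$. Its derivative vanishes at $u=k$, and this holds for every $k\in(0,1)$. Hence $\bar g'=F/\chi$ and $\mc J(\nu_u)=Q_k(u)$. Letting $u$ tend to $0$ or $1$ gives the values of $-g_y$ on constant words. A blocked word stays blocked when a zero is appended. By (H1) and (H2), $g$ is unchanged when we append this zero and delete the first letter. So $g$ equals $g(0\cdots0)$ on all blocked words.
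\end{proof}

\subsection{One-block estimate}
From now on $\pi$ is a law on words of length $\ell_0=4r+2m$. For $a=(a_0,a_1,a_2)$, set
\begin{align*}
\bar e(\pi)&=\frac1{m+1}\sum_{y=2r}^{2r+m}\E_\pi[e_y],\\
\mc W_a(\pi)&=\frac1{m+1}\sum_{y=2r}^{2r+m}\E_\pi\big[(a_0-a_2j_{y-r})e_y+(a_1+a_2\eta(y))J_{y+r}\big].
\end{align*}
Both depend only on the law $\pi^\circ$ of the first $\ell_0-m$ letters. By \eqref{eq:log}, $|\mc W_a|\le C(1+\mc D)$. We measure the lack of exchangeability and of independence by
\[
\mc X(\pi)=\sum_{\alpha,\alpha'}\big(\pi(\alpha)-\pi(\alpha')\big)^2,\qquad
\mc V(\pi)=\sum_{\lambda,\alpha}\operatorname{Cov}_\pi(\one_\lambda,\one_\alpha)^2 .
\]
The first sum is over pairs of equivalent active words of length $\ell_0$. The second is over nonempty words $\lambda$ and active words $\alpha$ of total length $\ell_0$. There, $\one_\lambda$ indicates that the word begins with $\lambda$, and $\one_\alpha$ that it ends with $\alpha$.

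Unlike the usual one-block estimate, the next lemma has no additive error. This is what will lead to estimates in total variation.

\begin{lemma}[One-block estimate]\label{lem:oneblock}
If $a$ satisfies \eqref{eq:damping}, then for each $\eps>0$ there is $C_\eps$ such that
\[
\mc W_a\le-c_*\bar e+\eps\mc H+C_\eps(\mc D+\mc X+\mc V).
\]
\end{lemma}

\begin{proof}
Let $\theta$ be the probability that the word ends with $1^m$, and let $p$ be the probability that it begins with $1$. Put $d=\theta^{-1}(\mc X+\mc V)^{1/2}$. We claim that, if $\theta>0$,
\begin{equation}\label{eq:product}
\|\pi^\circ-\nu_p\|\le Cd .
\end{equation}
Indeed, the terms of $\mc V$ with $\alpha=1^m$ give $\pi^\circ(\lambda)=\pi(\lambda1^m)/\theta+O(d)$. The words $\lambda1^m$ are active, so $\pi^\circ$ is exchangeable up to $O(d)$. The terms of $\mc V$ in which $\lambda$ is a single letter show that, under $\pi^\circ$, the first letter is independent of the others up to $O(d)$. The same is then true of every letter, and \eqref{eq:product} follows.

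Suppose now that the lemma fails for some $\eps$. Then there are $\pi_j$ with
\begin{equation}\label{eq:contra}
(\mc W_a+c_*\bar e-\eps\mc H)(\pi_j)>j\,(\mc D+\mc X+\mc V)(\pi_j).
\end{equation}
Since $|\mc W_a|\le C(1+\mc D)$, we have $(\mc D+\mc X+\mc V)(\pi_j)\to0$. We may assume that $\pi_j\to\pi$, and then $\mc X(\pi)=\mc V(\pi)=0$. There are two cases.

If $\theta(\pi)>0$, then $\pi^\circ=\nu_p$ by \eqref{eq:product}. By Lemma \ref{lem:current}, $\bar e(\pi_j)\to S_k(p)$, and $\mc W_a(\pi_j)$ converges to the left-hand side of \eqref{eq:damping} at the equilibrium state of density $p$. When $p\in\{0,1\}$, we use here that the logarithmic terms of $J$ tend to zero by \eqref{eq:log}.

If $\theta(\pi)=0$, then $\pi$ charges only blocked words, because each active word is equivalent to one which ends with $1^m$. Blocked words admit no move. By \eqref{eq:log} and Lemma \ref{lem:current},
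\[
\mc W_a(\pi_j)\to a_0\mathsf s+(a_1+a_2u)Q_k(0),
\]
where $\mathsf s=\lim\bar e(\pi_j)$ and $u$ is the mean density of the sites $2r,\dots,2r+m$ under $\pi$. We have $u\le u_m$. Also $S_k(u)\le\mathsf s\le\widehat S_k(u)$, by Jensen's inequality and because $\widehat S_k$ is affine. So the limit is the left-hand side of \eqref{eq:damping} at a blocked state.

In both cases $\lim(\mc W_a+c_*\bar e)(\pi_j)\le0$. This contradicts \eqref{eq:contra} unless $\pi=\nu_k$. Near $\nu_k$, the function $\mc W_a+c_*\bar e$ is smooth. Its differential vanishes at $\nu_k$, by Lemma \ref{lem:current} applied to $J_{y+r}$ conditionally on $\mc F_y$. It is nonpositive at each $\nu_p$. By the mean value theorem, Pinsker's inequality and \eqref{eq:product},
\[
(\mc W_a+c_*\bar e)(\pi_j)\le C\,\mc H(\pi_j)^{1/2}\,(\mc X+\mc V)(\pi_j)^{1/2}
\]
for large $j$. This again contradicts \eqref{eq:contra}.
\end{proof}

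\subsection{Path argument}
We return to the process. Let $\pi_z$ be the conditional law of $\eta(z)\cdots\eta(z+\ell_0-1)$ given $\mc F_{z-1}$. Sums over $z$ are restricted to $|z|\le N-2\ell_0-r_0$. For small $\beta$ we have
\begin{equation}\label{eq:sumH}
\sum_z\E[\varphi_z\mc H(\pi_z)]\le2\ell_0\mc E,\qquad\sum_z\E[\varphi_z\bar e(\pi_z)]\ge\tfrac12\mc E-C\mc R .
\end{equation}

\begin{lemma}\label{lem:path}
For each $\eps'\in(0,1)$,
\begin{align}
\sum_z\E[\varphi_z(\mc D+\mc X)(\pi_z)]&\le C\mathfrak D,\label{eq:path1}\\
\sum_z\E[\varphi_z\mc V(\pi_z)]&\le C(\beta+\eps')\mc E+\frac C{\eps'}\mathfrak D+C\mc R.\label{eq:path2}
\end{align}
\end{lemma}

\begin{proof}
Consider a move $\eta\to\eta'$ in $W_x$. For $y\ge x+r-1$, let $R^{(y)}$ be the ratio of the probabilities of the restrictions of $\eta'$ and $\eta$ to $[-N,y]$. This is a martingale in $y$ which starts from $R_{x,\xi'}$, and
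\[
\E[\Psi(R^{(y)})\,|\,\mc F_{y-1}]=\Psi(R^{(y-1)})+K_{x,\xi',y}\qquad\text{for }y\ge x+r .
\]
Summing this identity gives $\sum_z\E[\varphi_z\mc D(\pi_z)]\le C\mathfrak D$. The same bound holds for words of any other fixed length.

Next, let $\pi$ be the conditional law of the sites $z-r_0,\dots,z+\ell_0+r_0-1$ given $\mc F_{z-r_0-1}$. Let $\alpha,\alpha'$ be equivalent active words of length $\ell_0$. With $\lambda,\lambda'$ ranging over the words of length $r_0$, the Cauchy--Schwarz inequality gives
\[
\E\big[(\pi_z(\alpha)-\pi_z(\alpha'))^2\,\big|\,\mc F_{z-r_0-1}\big]\le4\sum_{\lambda,\lambda'}\Big(\sqrt{\pi(\lambda\alpha\lambda')}-\sqrt{\pi(\lambda\alpha'\lambda')}\Big)^2 .
\]
Since $\Psi(R)\ge(\sqrt R-1)^2$, the function $\sqrt\pi$ changes by at most $C\mc D(\pi)^{1/2}$ along a move or a reversed move. By (H2) the right-hand side is at most $C\mc D(\pi)$. This proves \eqref{eq:path1}.

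For \eqref{eq:path2}, fix an active word $\alpha$ of length less than $\ell_0$. Let $Z_z$ be the conditional probability, given $\mc F_{z-1}$, that $\alpha$ is read starting at $z$, minus $\nu_k(\alpha)$. Then $Z_z^2\le\mc H(\pi_z)$ by Pinsker's inequality. The drift $B_z=\E[Z_{z+1}-Z_z|\mc F_{z-1}]$ is the difference of the $\pi_z$-probabilities of beginning with $0\alpha$ or $1\alpha$ and of beginning with $\alpha0$ or $\alpha1$. These words are active and pairwise equivalent, so $B_z^2\le C\mc X(\pi_z)$. Now
\[
\E[\varphi_z(Z_{z+1}-Z_z)^2]=\E[\varphi_z(Z_{z+1}^2-Z_z^2)]-2\E[\varphi_zZ_zB_z].
\]
We sum over $z$, and use a summation by parts for the first term and Young's inequality for the second. By \eqref{eq:sumH} and \eqref{eq:path1}, the sum is bounded by the right-hand side of \eqref{eq:path2}. Finally, if $\lambda$ has length $i$, then
\[
\operatorname{Cov}_{\pi_z}(\one_\lambda,\one_\alpha)^2=\operatorname{Cov}(\one_\lambda,Z_{z+i}-Z_z\,|\,\mc F_{z-1})^2\le\E[(Z_{z+i}-Z_z)^2\,|\,\mc F_{z-1}],
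\]
and \eqref{eq:path2} follows.
\end{proof}

\subsection{Summing the errors}
Let $a^i=(a_0^i,a_1^i,a_2^i)$ be the gradient of $\Phi_i$. Away from the ends of the box, Taylor's formula gives
\begin{align*}
\partial_t\varphi_y+\mc L\varphi_y&=\beta\varphi_y\Big(\sum_i\vartheta_{i,y}(a^i_0-a^i_2j_{y-r})+O(\beta)\Big),\\
\varphi_y-\varphi_{y-1}&=\beta\varphi_y\Big(\sum_i\vartheta_{i,y}(a^i_1+a^i_2\eta(y-r))+O(\beta)\Big).
\end{align*}
We insert this in Lemma \ref{lem:production}, and we replace $\varphi_y\vartheta_{i,y}$ by its value at the left end $z$ of the block used in $\mc W_a$. This creates further relative errors $O(\beta)$. All errors which multiply $J_y$ are $\mc F_{y-r}$-measurable, and $\E[J_y|\mc F_{y-r}]=\mc J(\pi_{y-r+1})$ is bounded in Lemma \ref{lem:current}. The sites near the ends contribute at most $C\mc R+C\beta\mathfrak D$, by \eqref{eq:log} applied to the windows $W_x$. Therefore
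\[
\mc E'\le\beta\sum_{z,i}\E\big[\varphi_z\vartheta_{i,z}\mc W_{a^i}(\pi_z)\big]+C\beta^2\mc E-(1-C\beta)\mathfrak D+C\mc R .
\]
We apply Lemma \ref{lem:oneblock} to the damping $\Phi_i$, with a common $c_*$, and the bound $\mc W_a+c_*\bar e\le C(1+\mc D)$ to the others. By \eqref{eq:sumH} and Lemma \ref{lem:path},
\[
\mc E'\le\beta\Big(-\frac{c_*}2+2\ell_0\eps+C_\eps(\beta+\eps')\Big)\mc E-\Big(1-\frac{C_\eps\beta}{\eps'}\Big)\mathfrak D+C_\eps\mc R .
\]
Choosing first $\eps$, then $\eps'$ and then $\beta_0$ small, we obtain \eqref{eq:goal} with $c=c_*/4$. Gronwall's lemma completes the proof of Theorem \ref{thm:entropy}. \qed

\section{Corollaries of the weighted entropy inequality}\label{sec:cor}

We now prove the two results used in Section \ref{sec:strategy}. We use repeatedly that $|p_y-k|\le\sqrt{e_y}$, and that $M_y=\sum_{z\le y}(\eta_t(z)-p_z)$ is a martingale in $y$ with bounded increments.

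\subsection{Upper bounds on the height}
A \emph{plane of slope $k$} is a function of the form $kx-F(k)t+\text{const}$.

\begin{lemma}\label{lem:plane}
Let $k$ be regular and $\delta>0$. There is $c>0$ such that, for large $t$ and every deterministic $h_0$ with $h_0(x)\le kx$ for $|x|\le vt$,
\[
\P\big(h_t(0)\ge-F(k)t+\delta t\big)\le e^{-ct}.
\]
\end{lemma}

\begin{proof}
Let $d_s(y)=h_s(y)-ky+F(k)s$. By (F2), we may fill the sites on the left of $[-vt,vt]$, empty those on its right, and work in a box with $N=\lceil Vt\rceil$. Then $d_0\le0$ everywhere. If $V$ is large, also $d_s(\pm N)\le0$ for all $s\le t$.

Take the single function $\Phi(s,y,h)=h-ky+(F(k)-\delta/4)s$. The left-hand side of \eqref{eq:damping} is $G_k-\delta\mathsf s/4$, so $\Phi$ is damping. Theorem \ref{thm:entropy} with $\beta=\beta_0$ gives $\mc E(t)\le Ct$. Hence
\[
U=\sum_y|p_y-k|\,\one\{d_t(y)>\delta t/2\}
\]
has expectation at most $Ct\,e^{-\beta\delta t/8}$. If $d_t(0)\ge\delta t$, let $y_0<0$ be the last site where $d_t\le\delta t/2$. Then $\delta t/2\le M_0-M_{y_0}+U$. The Azuma--Hoeffding and Markov inequalities, with a union bound over $y_0$, finish the proof.
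\end{proof}

\begin{lemma}\label{lem:barrier}
Let $\zeta$ be the maximum of three planes with slopes in $[\rho_-,\rho_+]$, and let $0<\eps<1<A$. There is $c>0$, independent of $\zeta$, such that the following holds for large $L$. If $h_0\le\zeta(0,\cdot)$ for $|x|\le(1+2v)AL$, then
\[
\P\big(h_t(x)>\zeta(t,x)+4\eps L\big)\le e^{-cL}\qquad\text{for }|x|\le AL,\ t\le AL .
\]
\end{lemma}

\begin{proof}
Call the planes $\zeta_i$ and put $\tilde\zeta=\eps L\log\sum_ie^{\zeta_i/(\eps L)}$. Then $\zeta\le\tilde\zeta\le\zeta+2\eps L$, and the second derivatives of $\tilde\zeta$ are $O(1/(\eps L))$. Its gradient is a convex combination of those of the planes. So $\partial_x\tilde\zeta\in[\rho_-,\rho_+]$, and $\partial_t\tilde\zeta\ge-F(\partial_x\tilde\zeta)$ by concavity.

Fix a small $\theta>0$ and a finite $\theta$-net of $[\rho_-,\rho_+]$, and let $\tau=\theta L$. Suppose that $h_s\le\tilde\zeta(s,\cdot)+E$ within distance $v\tau$ of $x$. Choose $k$ in the net within $\theta$ of $\partial_x\tilde\zeta(s,x)$. On that interval,
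\[
h_s(y)\le\tilde\zeta(s,x)+k(y-x)+E+C\theta\tau/\eps .
\]
By Lemma \ref{lem:plane} with $\delta=\theta$ and the Markov property, $h_{s+\tau}(x)\le\tilde\zeta(s+\tau,x)+E+C\theta\tau/\eps$, except with probability $e^{-cL}$. We iterate this at most $A/\theta$ times, with a union bound over $x$. The accumulated error is at most $CA\theta L/\eps$. By (F1), the last incomplete time step adds at most $C\theta L$, except with probability $e^{-cL}$. Both errors are less than $\eps L$ if $\theta$ is small.
\end{proof}

\subsection{Proof of Proposition \ref{prop:squeeze}}
Start from $\nu_\omega$ with $h_0(0)=0$. On the two sides of $[-L,L]$, the mean of $h_0$ is given by two planes $\zeta_\pm$ of slopes $\rho_\pm$. They meet along the line $x(s)=x_\omega+\sigma s$. We use the reference density $k=\rho_+$.

\medskip\noindent\textbf{a) Choice of the weights.} For $0<\kappa<k$ and $V>0$, let
\begin{gather*}
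\Phi_1=h-\zeta_+(s,y)+\kappa(y-x(s)),\\
\Phi_2=\Phi_1+2(y-x(s)),\qquad\Phi_3=N/2-y-Vs .\end{gather*}
For $\Phi_1$, the left-hand side of \eqref{eq:damping} is $G_k+\kappa(\mathsf q-\sigma\mathsf s)$. As $u\to k$ we have $Q_k(u)/S_k(u)\to v_+<\sigma$. Outside any neighbourhood of $u=k$, the function $G_k$ is bounded above by a negative constant. So $\Phi_1$ is damping if $\kappa$ is small. Since $|\mathsf q|\le C\mathsf s$ on $\Sigma_k$, the function $\Phi_3$ is damping if $V$ is large. We fix such $\kappa$ and $V$, and call $c_0$ the constant $c$ of Theorem \ref{thm:entropy}. It does not depend on $\delta$. We put $\eps=\kappa\delta/20$.

\medskip\noindent\textbf{b) The height at the shock.} Let $Y(s)=h_s(\lfloor x(s)\rfloor)-\zeta_+(s,x(s))$ and $\zeta_0=\bar\rho x-F(\bar\rho)s+L$. We have $h_0\le\zeta_0(0,\cdot)$ on $[-L,L]$. By Hoeffding's inequality, $h_0\le\max(\zeta_-,\zeta_0,\zeta_+)+\eps L$ on any fixed multiple of $[-L,L]$, except with probability $e^{-cL}$. By strict concavity, $\zeta_0-\zeta_+\le C_1L-c_1s$ along the line $x(s)$, where $C_1,c_1>0$ depend only on the model and on $\rho_\pm$. For any fixed $C_0$ and all $s\le C_0L$, Lemma \ref{lem:barrier} gives
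\[
\P\big(Y(s)>(C_1L-c_1s)_++5\eps L\big)\le e^{-cL}.
\]
By (F1), $\E[e^{2\beta Y(s)}]\le e^{C\beta L}$ for $\beta\le1$. Hence, if $\beta$ is small enough in terms of $\eps$ and $C_0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:Y}
\E\big[e^{\beta Y(s)}\big]\le2\exp\big(\beta(C_1L-c_1s)_++5\beta\eps L\big).
\end{equation}

\medskip\noindent\textbf{c) Decay of the weighted entropy.} Consider the process in a large box. We condition on the initial configuration in $[-N,-L)$, which fixes the height at the left end, then apply Theorem \ref{thm:entropy} and average. From now on this conditioning is included in the definition of $p_y$. For fixed $L$, local quantities converge as $N\to\infty$ to those of the process on $\Z$, and so does the expectation in \eqref{eq:Y}, by (F1).

The increments of $h$ lie in $\{0,1\}$. Thus
\begin{align*}
\Phi_2&\le Y(s)-|y-x(s)|+C&&\text{for }y\le x(s),\\
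2\Phi_1-\Phi_2&\le Y(s)-|y-x(s)|+C&&\text{for }y\ge x(s).
\end{align*}
Since $\varphi_y\vartheta_{2,y}\le\min(e^{\beta\Phi_2},e^{\beta(2\Phi_1-\Phi_2)})$, we get $\mc R(s)\le C_\beta\E[e^{\beta Y(s)}]+e^{-\beta N/2}$. At time zero $e_y=0$ for $y>L$, so $\mc E(0)\le C_\beta e^{\beta C_2L}$, where $C_2$ depends only on $\rho_\pm$. We choose
\[
C_0=2+\frac{C_1}{c_1}+\frac{C_1+C_2}{c_0},\qquad t=C_0L .
\]
Then $C_2L\le c_0t$, and $(C_1L-c_1s)_+\le c_0(t-s)$ for all $s\le t$. Fix $\beta\le\beta_0$ such that \eqref{eq:Y} holds. Theorem \ref{thm:entropy} gives $\mc E(t)\le e^{6\beta\eps L}$ for $L$ large and then $N$ large.

Let $d(y)=h_t(y)-\zeta_+(t,y)$. We call a site $y\ge x(t)$ \emph{high} if
\[
d(y)\ge8\eps L-\tfrac\kappa2(y-x(t)).
\]
Fix an integer $y_2$ and let $N$ be large. At a high site $y\le y_2$ we have $3\varphi_y\ge\exp(8\beta\eps L+\beta\kappa(y-x(t))/2)$. By the Cauchy--Schwarz inequality,
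\begin{equation}\label{eq:high}
\sum_{x(t)\le y\le y_2}\E\big[|p_y-k|\,\one\{y\text{ is high}\}\big]\le C_\beta e^{-\beta\eps L}.
\end{equation}

\medskip\noindent\textbf{d) The sites on the right of $I$ are high.} Let $y_1=\lceil AL\rceil$, where $A$ is a large constant, and take $y_2\ge y_1$. By Hoeffding's inequality and (F1), a site $y\ge y_1$ is high except with probability $Ce^{-cy}$. By Hoeffding's inequality, (F2) and (F3), we have $d(y_1)\ge-\eps L$ except with probability $e^{-cL}$.

Suppose that these events occur and that some site of $[x(t)+\delta L,y_1]$ is not high. Let $y_0$ be the last such site. By the choice of $\eps$, $d(y_0)<-2\eps L$. Therefore
\[
\eps L<d(y_1)-d(y_0)\le M_{y_1}-M_{y_0}+\sum_{y_0<y\le y_1}|p_y-k|\,\one\{y\text{ is high}\}.
\]
By the Azuma--Hoeffding inequality and \eqref{eq:high}, this has probability at most $e^{-cL}$. We can thus remove the indicator from \eqref{eq:high}:
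\[
\sum_{x(t)+\delta L<y\le y_2}\E|p_y-\rho_+|\le e^{-cL},
\]
with $c$ independent of $y_2$. Coupling the sites one after the other, we see that this sum bounds the change in total variation caused by resampling the sites of $(x(t)+\delta L,y_2]$ with density $\rho_+$. Let $N\to\infty$ and then $y_2\to\infty$. We conclude that resampling all sites on the right of $I$ changes $\nu_\omega P_t$ by at most $e^{-cL}$.

\medskip\noindent\textbf{e) The left side.} We reveal the sites from right to left, take $k=\rho_-$ and $\kappa<1-k$, and use
\begin{gather*}
\Phi_1=h-\zeta_-(s,y)-\kappa(y-x(s)),\\
\Phi_2=\Phi_1-2(y-x(s)),\qquad\Phi_3=N/2+y-Vs .
\end{gather*}
Now $\Phi_1$ is damping for small $\kappa$ because $v_->\sigma$. Since $\zeta_-=\zeta_+$ on the line $x(s)$, step b) is unchanged, and steps c) and d) are mirrored. We take for $c_0$ the smaller of the constants obtained on the two sides. Then resampling the sites on the left of $I$ with density $\rho_-$ also changes $\nu_\omega P_t$ by at most $e^{-cL}$. The map $\Pi_I$ is the composition of the two resamplings, and each of them is a contraction. The proposition follows. \qed

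\subsection{Boltzmann--Gibbs principle}
The last ingredient is an equilibrium estimate. Its proof follows the use of mobile clusters in \cite{BGS}.

\begin{lemma}\label{lem:BG}
Let $\eta_0\sim\nu_\rho$ with $0<\rho<1$, and let $w_x=j_x-F(\rho)-F'(\rho)(\eta(x)-\rho)$. Then
\[
\frac1K\int_0^K\frac1{\sqrt n}\sum_x\psi\Big(\frac xn\Big)w_x(\eta_s)\,ds\longrightarrow0\quad\text{in }L^2\text{ as }n,K\to\infty,
\]
uniformly over functions $\psi$ with bounded $C^1$ norm and with support in a fixed compact set.
\end{lemma}

\begin{proof}
Expand $w_0$ in the products $f_A=\prod_{x\in A}(\eta(x)-\rho)$. There is no constant term. The linear coefficients add up to zero, so the linear part is negligible after a summation by parts. It remains to treat $f_A$ for $|A|\ge2$.

Let $f_i$ be obtained from $f_0=f_A$ by moving the last site of $A$ by $i$ steps to the right, and let $\bar f=\ell^{-1}\sum_{i=1}^\ell f_i$. Let $B$ be the event that the $\ell$ sites on the left of $A$ contain $1^m$. We write
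\[
f_0=\bar f+(f_0-\bar f)\one_{B^c}+(f_0-\bar f)\one_B .
\]
All translates of all the $f_i$ are orthogonal, so the first term contributes $O(\ell^{-1/2})$ to the $L^2$ norm. For each $i$ the translates of $f_i\one_{B^c}$ are orthogonal, so the second term contributes $O(\nu_\rho(B^c)^{1/2})$.

For the third term we use the Kipnis--Varadhan bound for stationary processes \cite[Lemma 2.4]{KLO}:
\[
\E\Big[\Big(\int_0^KU(\eta_s)\,ds\Big)^2\Big]\le CK\sup_{\phi\text{ local}}\big\{2\nu_\rho(U\phi)-\nu_\rho(\phi\,(-\mc L\phi))\big\}.
\]
If $T_i$ exchanges the old and the new position of the last site, then
\[
\nu_\rho\big((f_0-f_i)\one_B\,\phi\big)=\nu_\rho\big(f_0\one_B\,(\phi-\phi\circ T_i)\big).
\]
On $B$, assumption (H2) realizes $T_i$ by moves and reversed moves within distance $C_\ell$ of the origin. The square of the last expression is therefore at most $C_\ell$ times the part of the Dirichlet form of $\phi$ carried by these moves. Summing over translates, the supremum above is at most $C_\ell$, so the third term contributes $O(C_\ell K^{-1/2})$. Let $K\to\infty$ and then $\ell\to\infty$.
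\end{proof}

\end{document}
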